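\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cz}{{\mathbb C}}
\newcommand{\gz}{{\mathbb Z}}
\newcommand{\rz}{{\mathbb R}}
\newcommand{\dz}{{\mathbb D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\spk}[1]{\langle#1\rangle}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\title[The $F$-theorem for the Dirac field]{The entropic $F$-theorem and the extremality of discs\\ for the Dirac field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The entropic $F$-theorem is proved for the free massive Dirac field in two space dimensions. The renormalized entanglement entropy $S$ of a smooth planar region is defined as the finite part of the mutual information across a thin strip around its boundary. For a disc, $S$ is a strictly concave function of the radius $R$, and $RS'-S$ decreases strictly from the free energy $F$ of the three-sphere to zero. For the massless field and a region with $N$ boundary curves we show that $S\le -NF$, with equality only for discs. Following an idea from Seiler's calculus for problems with global projection conditions, the finite part is obtained from a twisted homogeneous boundary symbol together with a limit operator. The limit operator does not depend on the regularization, and this makes both Lorentz invariance and strong subadditivity available.
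\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Entanglement entropy has become a standard means of counting degrees of freedom in quantum field theory. In two space dimensions the vacuum entropy of a disc of radius $R$ has a divergent part proportional to the perimeter, and the remainder $S$ is expected to have an intrinsic meaning. For a conformal theory it should equal $-F$, where $F$ is the free energy on the three-sphere, cf. Casini, Huerta, Myers \cite{CHM}. Myers, Sinha \cite{MySi} and Jafferis, Klebanov, Pufu, Safdi \cite{JKPS} conjectured that $F$ decreases under the renormalization group. Liu and Mezei \cite{LiMe} proposed $\calF=RS'-S$ as an interpolating function, and Casini and Huerta \cite{CaHu12} derived its monotonicity from strong subadditivity and Lorentz invariance. This statement is known as the \emph{entropic $F$-theorem}. Its derivation operates with infinite quantities and presupposes that a union of many boosted discs has the entropy of a disc.

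In \cite{CHMY}, Casini, Huerta, Myers, and Yale reformulated the problem in terms of a finite quantity. Let $\Omega\subset\rz^2$ be bounded and smooth, and let $I_\eps$ be the mutual information between $\Omega$ and its complement after the $\eps$-neighborhood of $\partial\Omega$ has been removed from both. The expansion
\begin{equation}\label{eq:intro}
 I_\eps=\mathsf a\,|\partial\Omega|\,\eps^{-1}+2S(\Omega)+o(1),\qquad\eps\to0,
\end{equation}
then serves as the definition of $S$. Two properties of $S$ are predicted:
\begin{itemize}
 \item[i)] For discs, $\calF$ decreases from the value of $F$ at the ultraviolet fixed point to its value at the infrared fixed point.
 \item[ii)] In a conformal theory, discs maximize $S$ among all regions.
\end{itemize}
The second question goes back to Astaneh, Gibbons, Solodukhin \cite{AGS}. Mezei \cite{Meze} treated small deformations of the disc, and Bueno, Casini, Lasso Andino, and Moreno \cite{BCLM} gave a general physical argument, again based on strong subadditivity.

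To our knowledge, neither i) nor ii) has been proved mathematically for any field in two space dimensions. Longo and Xu \cite{LoXu} computed the mutual information of chiral fermions on the line. Xu proved its finiteness for general free fermions \cite{Xu20} and studied singular limits for the massive field in one space dimension \cite{Xu23}. With a momentum cut-off, Finster, Lottner, and Sobolev \cite{FLS} obtained the leading area term for the Dirac vacuum, and Bollmann \cite{Boll} found further terms for cubes and analytic test functions, a class which excludes the entropy. In the physics literature, Abate and Martinek \cite{AbMa} recently analyzed the mutual information of spheres for massless fermions.

In this paper we prove i) and ii) for the free two-component Dirac field of mass $m$. The expansion \eqref{eq:intro} is established for every smooth region in Theorem \ref{thm:entropy}. For $m\neq0$, Theorem \ref{thm:F} states that $\calF$ decreases strictly from
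\begin{equation}\label{eq:F}
 F=\frac{\log2}{4}+\frac{3\zeta(3)}{8\pi^2}
\end{equation}
to $0$; this is the free energy computed in \cite{KPS}. For $m=0$, Theorem \ref{thm:disc} states that $S(\Omega)\le-NF$ if $\partial\Omega$ consists of $N$ curves, and that equality characterizes discs. We make no claim about interacting theories.

Our approach rests on an idea of Seiler \cite{Seil}, developed there for resolvents of boundary problems with global projection conditions, in continuation of work of Grubb and Seeley \cite{GrSe}. If a pseudodifferential projection which does not depend on a large parameter $\mu$ is combined with operators which do, the boundary symbol is singular at the point $(\xi',\mu)=(0,1)$ and no longer governs the problem. It has to be complemented by a \emph{limit operator}, attained as $\mu\to\infty$ at fixed tangential frequency $\xi'$, and the two are matched by an \emph{angular symbol}. For us the projection is the vacuum and $\mu=1/\eps$. The boundary symbol belongs to a one-dimensional Dirac field and produces the divergent term in \eqref{eq:intro}. The finite part is determined by the limit operator and the angular symbol. We borrow this scheme but not the theorems of \cite{Seil}: our projection lacks the transmission property, and the singularity of the entropy function requires estimates up to the edge of the spectrum.

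What makes the limit operator useful here is that different regularizations share it. For i) we transport it to a light cone. There the massless vacuum is invariant under a dilation of each single light ray, the mass is a Hilbert--Schmidt perturbation, and the averaging argument of \cite{CaHu12} can be carried out with finite quantities. Comparing two vacua on a light cone is an idea of Casini, Test\'e, and Torroba \cite{CTT1,CTT2}; see also Brunetti, Moretti \cite{BrMo}. For ii) we pass to a momentum cut-off, for which strong subadditivity holds exactly. As in \cite{BCLM} we compare with inscribed discs. We build the whole region from discs along a Delaunay triangulation, so that no maximizer has to be assumed to exist.

Section \ref{sec:2} reduces the mutual information to resolvent traces. Their asymptotics are derived in Section \ref{sec:3}, and the renormalized entropy is introduced in Section \ref{sec:4}. Sections \ref{sec:5} and \ref{sec:6} contain the proofs of i) and ii).

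\section{Mutual information and resolvent traces}\label{sec:2}

\subsection{Quasi-free states}

With the Pauli matrices $\sigma_j$ and $D=-i\partial$ let
$$H=\sigma_1D_1+\sigma_2D_2+m\sigma_3,\qquad \Pi=1_{(0,\infty)}(H)\qquad\text{in }L^2(\rz^2,\cz^2).$$
The charge conjugation $\psi\mapsto\sigma_1\overline\psi$ preserves supports and interchanges $\Pi$ and $1-\Pi$. We write $A_V$ for the compression of an operator $A$ to a subspace $V$, and $h(p)=-p\log p-(1-p)\log(1-p)$.

\begin{definition}
The mutual information of two disjoint measurable sets $E_\pm$ is
$$I(E_+,E_-)=\sup\big(\Tr h(\Pi_{V_+})+\Tr h(\Pi_{V_-})-\Tr h(\Pi_{V_+\oplus V_-})\big),$$
where $V_\pm$ run through the finite-dimensional subspaces of $L^2(E_\pm,\cz^2)$.
\end{definition}

By martingale convergence this is Araki's relative entropy of the vacuum with respect to the product of its restrictions, cf. \cite{LoXu}. Now let $0\le P\le1$ be any operator and $\beta>0$. Set $G=(P+\beta)^{-1}$, and let $G_E$ be the inverse of $\chi_E(P+\beta)\chi_E$ in $L^2(E,\cz^2)$, extended by zero. With $\chi_\pm=\chi_{E_\pm}$, $K_\pm=\chi_\pm P\chi_\mp$, and $B=G_{E_+}^{1/2}PG_{E_-}^{1/2}$ define $J(E_+,E_-;\beta)=-\log\det(1-BB^*)$ and
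\begin{equation}\label{eq:X}
 X=\sum_\pm\big(\chi_\pm G_{E_+\cup E_-}\chi_\pm-G_{E_\pm}\big)
  =\sum_\pm G_{E_\pm}K_\pm G_{E_+\cup E_-}K_\mp G_{E_\pm}.
\end{equation}
The two expressions agree by Schur's formula, and they show that $0\le X\le1/\beta$. The following resolvent representation is essentially known, cf. \cite{CaHu09,LoXu}.

\begin{lemma}\label{lem:J}
Let $K_\pm$ be Hilbert--Schmidt operators.
\begin{itemize}
 \item[a)] As $V_\pm$ exhaust $L^2(E_\pm,\cz^2)$, $J(E_+,E_-;\beta)$ is the increasing limit of
 $$\log\det(P+\beta)_{V_+}+\log\det(P+\beta)_{V_-}-\log\det(P+\beta)_{V_+\oplus V_-}.$$
 \item[b)] $J(E_+,E_-;\beta)=\int_\beta^\infty\Tr X(\beta')\,d\beta'$.
 \item[c)] If $P=\Pi$, then $I(E_+,E_-)=2\int_0^\infty\beta\Tr X(\beta)\,d\beta$.
\end{itemize}
\end{lemma}
\begin{proof}
The expression in a) equals $-\log\det(1-B'B'^*)$, where $B'$ is the compression of $B$ to the subspaces $(\chi_\pm P\chi_\pm+\beta)^{1/2}V_\pm$. This gives a). In finite dimensions b) follows by differentiation. It passes to the limit because the compressions of $K_\pm$ converge in Hilbert--Schmidt norm and the resolvents converge strongly. Finally, $\int_0^L\log(p+\beta)\,d\beta$ equals $-p\log p+o(1)$ as $L\to\infty$, up to an affine function of $p$, and affine functions cancel in a). So c) follows from monotone convergence, charge conjugation, and b).
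\end{proof}

\subsection{Three regularizations and their limit operator}

Let $\Omega\subset\rz^2$ be a bounded open set with smooth boundary, and let $t$ be the signed distance to $\partial\Omega$, positive in $\Omega$. Fix $\Phi\in C_0^\infty(\rz)$ with $0\le\Phi\le1$ and $\Phi=1$ on $[-1,1]$.

\begin{definition}\label{def:reg}
The \emph{limit operator} $X_0$ is the operator \eqref{eq:X} for $P=\Pi$ and $E_\pm=\{\pm t>0\}$. For $\eps>0$, $X_\eps$ denotes one of the following:
\begin{itemize}
 \item[(G)] the operator \eqref{eq:X} for $P=\Pi$ and $E_\pm=\{\pm t>\eps\}$ $($gap$)$,
 \item[(U)] the operator \eqref{eq:X} for $P=\Pi\,\Phi(\eps H)$ and $E_\pm=\{\pm t>0\}$ $($ultraviolet cut-off$)$,
 \item[(T)] the operator $X_01_{|t|>\eps}$ $($truncation$)$.
\end{itemize}
\end{definition}

For $\eps=0$ put $T_\pm=\chi_\pm\Pi\chi_\pm$. Then $K_\pm K_\mp=T_\pm(1-T_\pm)$ and $X_0=h_\beta(T_+)+h_\beta(T_-)$, where
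\begin{equation}\label{eq:hbeta}
 h_\beta(p)=\frac1\beta-\frac{p}{\beta(1+\beta)}-\frac1{p+\beta}=\frac{p(1-p)}{\beta(1+\beta)(p+\beta)}.
\end{equation}
Note that $\int_0^\infty\beta h_\beta(p)\,d\beta=-p\log p$.

\subsection{The boundary symbol}

Applying Definition \ref{def:reg} to the operator $\sigma_2D_t+M\sigma_3$, $M>0$, we obtain operators $X_\eps(M)$ in $L^2(\rz_t,\cz^2)$. They are twisted homogeneous in $(M,1/\eps)$ with respect to the dilations $(\kappa_\lambda u)(t)=\lambda^{1/2}u(\lambda t)$:
\begin{equation}\label{eq:twist}
 X_{\eps/\lambda}(\lambda M)=\kappa_\lambda X_\eps(M)\kappa_\lambda^{-1}.
\end{equation}
Hence $\Tr X_\eps(M)=y(\eps M)$ with a function $y$ that depends on $\beta$ and on the regularization. The part of the angular symbol is played by $X_0(M)$, which can be diagonalized; this is the one-particle form of the Bisognano--Wichmann theorem.

\begin{lemma}\label{lem:density}
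Let $p(\lambda)=(1+e^{2\pi\lambda})^{-1}$, and let $\mathsf K$ denote the modified Bessel function. For measurable $U\subset\rz$,
$$\Tr\big(1_UX_0(M)1_U\big)=\frac{2M}{\pi^2}\int_U\int_\rz h_\beta(p(\lambda))\cosh(\pi\lambda)\,\big|\mathsf K_{1/2+i\lambda}(M|t|)\big|^2\,d\lambda\,dt.$$
\end{lemma}
\begin{proof}
By symmetry let $U\subset\rz_+$. In a suitable basis of $\cz^2$,
$$(Av)(t)=\Big(\frac M{4\pi}\Big)^{1/2}\int e^{itM\sinh\theta}\begin{pmatrix}e^{\theta/2}\\ e^{-\theta/2}\end{pmatrix}v(\theta)\,d\theta$$
is an isometry of $L^2(\rz)$ onto the range of $\Pi$. The operator $A^*\chi_+A$ is the convolution with $(4\pi i\sinh\frac{\theta-i0}2)^{-1}$, i.e., it equals $p(D_\theta)$. Therefore $h_\beta(T_+)=\chi_+A\,(h_\beta(p)/p)(D_\theta)A^*\chi_+$. Now insert $\int e^{ix\sinh\theta+z\theta}d\theta=2e^{i\pi z/2}\mathsf K_z(x)$ for $x>0$, $z=i\lambda\pm\frac12$.
\end{proof}

We have $x\cosh(\pi\lambda)|\mathsf K_{1/2+i\lambda}(x)|^2\to\pi/2$ as $x\to0$, and $|\mathsf K_{1/2+i\lambda}|\le\mathsf K_{1/2}$. So the lemma and \eqref{eq:twist} give
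\begin{equation}\label{eq:c}
 \lim_{\delta\to0}\Tr\big((X_0(M')-X_0(M))1_{|t|>\delta}\big)=-c(\beta)\log\frac{M'}M,
\end{equation}
where
\begin{equation}\label{eq:cint}
 c(\beta)=\frac2\pi\int_\rz h_\beta(p(\lambda))\,d\lambda,\qquad
 \int_0^\infty\beta c(\beta)\,d\beta=\frac1{\pi^2}\int_0^1\frac{-\log p}{1-p}\,dp=\frac16 .
\end{equation}

\section{Trace asymptotics}\label{sec:3}

We write $\spk m=1+|m|$ and $a(\beta)=\frac1\pi\int_0^\infty y(x)\,dx$.

\begin{theorem}\label{thm:trace}
In each of the cases {\rm(G), (U), (T)} the limit
$$e_m(\Omega,\beta)=\lim_{\eps\to0}\big(\Tr X_\eps-a(\beta)|\partial\Omega|\eps^{-1}\big)$$
exists, and it is the same in all three. For fixed $m$ and uniformly in small $\eps$, the expression in brackets is $O(\beta^{-3})$ on every half-line $\beta\ge\beta_0>0$, and in case {\rm(G)} it is $O(\beta^{-19/10})$ for $\beta\le1$. If $\ell_i$ are the lengths of the components of $\partial\Omega$, then, for some $\gamma>0$,
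\begin{equation}\label{eq:largemass}
 \Big|e_m(\Omega,\beta)+c(\beta)\sum_i\log\Big(2\cosh\frac{m\ell_i}2\Big)\Big|\lesssim\spk m^{-\gamma}\min(\beta^{-19/10},\beta^{-3}).
\end{equation}
\end{theorem}

The rest of this section is devoted to the proof. We take $\beta\le1$, and in cases (U) and (T) also $\beta\ge\beta_0$, with constants depending on $\beta_0$. For $\beta\ge1$ one replaces each $G_E$ by $\beta G_E$ and uses the second expression in \eqref{eq:X}; the proofs then give for $\beta^3X_\eps$ the bounds which are stated for $\beta=1$. Throughout, $\eta>0$ is arbitrarily small, while $C$ and $\gamma$ are positive exponents that may change from line to line. Constants do not depend on $m$ unless $m$ is said to be fixed.

\subsection{Operators on the cylinder}

To simplify notation let $\partial\Omega$ be connected, of length $\ell$; in general one uses one cylinder for each component. Let $s$ be the arc length and $\vartheta(s)$ the tangent angle. In a collar of $\partial\Omega$, the unitary map $\psi\mapsto(1-\vartheta't)^{1/2}e^{i\vartheta\sigma_3/2}\psi$ transforms $H$ into the case $\nu=1$ of
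$$H^\nu=\tfrac12\sigma_1(bD_s+D_sb)+\sigma_2D_t+m\sigma_3,\qquad b=(1-\nu\vartheta'(s)\tau(t))^{-1},\quad\nu\in\{0,\pm1\}.$$
Here $\tau\in C_0^\infty(\rz)$ is odd and $\tau(t)=t$ for $|t|\le t_0$. We consider $H^\nu$ on the whole cylinder $\partial\Omega\times\rz$, acting on functions which are antiperiodic in $s$. Thus $D_s$ has the eigenvalues $k\in\frac{2\pi}\ell(\gz+\frac12)$. We write $Q_\Lambda=1_{|D_s|\le\Lambda}$, $\Lambda\ge1$, and $X^\nu_\eps$ for the operators associated with $H^\nu$.

Choose $\sup|\tau|$ so small that $\|(H^\nu-H^0)u\|\le\frac12\|D_su\|$. The massless part of $H^\nu$ is then invertible, and it anticommutes with $\sigma_3$. By ellipticity,
\begin{equation}\label{eq:ell}
 \|D_s^iD_t^ju\|+\spk m^{i+j}\|u\|\lesssim\big\||H^\nu|^{i+j}u\big\|.
\end{equation}
The antiunitary map $u\mapsto\sigma_3\overline{u(s,-t)}$ takes $H^1$ to $H^{-1}$. Consequently
\begin{equation}\label{eq:sym}
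 \Tr X^1_\eps Q=\Tr X_\eps^{-1}Q\quad\text{for every spectral projection $Q$ of $|D_s|$.}
\end{equation}

Write $P=f(H)$ and let $g$ be one of the functions $f$, $(f+\beta)^{-1}$, $f(f+\beta)^{-1}$. The total variation of $g$ and the functions $|x^ig^{(i)}(x)|$, $x\ne0$, are $O(1/\beta)$. Split $g=g_\delta+g^\delta$, where $\widehat{g_\delta}=\widehat g\,\Psi(\cdot/\delta)$ with $\Psi\in C_0^\infty(-1,1)$ equal to $1$ near $0$. Then
\begin{equation}\label{eq:gdelta}
 |g^\delta(x)|\lesssim\beta^{-1}(1+\delta|x|)^{-n}\quad\text{for every }n.
\end{equation}
By finite propagation speed, $g_\delta(H)$ enlarges supports by at most $\delta$ in the variable $t$. For two of our Dirac operators,
\begin{equation}\label{eq:duh}
 g_\delta(H)-g_\delta(H')=\int_{-\delta}^\delta v(x_0)\,\frac{e^{ix_0H}-e^{ix_0H'}}{x_0}\,dx_0,
\end{equation}
where $|v|$ is bounded by a multiple of the total variation of $g$.

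By a \emph{word} we mean a noncommutative polynomial in $\chi_\pm$, $P$, $G$, and $G_E$ with $E\in\{E_+,E_-,E_+\cup E_-\}$. Its norm is $O(\beta^{-C})$. If $\theta$ is the indicator function of a subset of $E$, then applying $\chi_E(P+\beta)$ to both sides shows that
\begin{equation}\label{eq:loc}
 G_E\theta=\chi_EG\theta+G_EP(1-\chi_E)G\theta.
\end{equation}
Inserting this in the second expression of \eqref{eq:X} we find, for $\{\pm t>\delta\}\subset E_\pm$,
\begin{equation}\label{eq:Xloc}
 X1_{\pm t>\delta}=\sum W(1-\chi_\pm)g(H)1_{\pm t>\delta},
\end{equation}
a finite sum with words $W$ and functions $g$ as above. Here $g$ may be replaced by $g^{\delta/2}$, provided $\delta\ge2\eps$ in case (G).

\subsection{Commutators and singular values}

Until Section \ref{sec:plane} we work on the cylinder.

\begin{lemma}\label{lem:comm}
Every word satisfies $\|\ad_{D_s}^jW\|\lesssim\beta^{-C-j/2}$ with $C$ independent of $j$. Moreover, $\|\partial_M^jX_\eps(M)\|\lesssim\beta^{-1-j/2}M^{-j}$.
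\end{lemma}
\begin{proof}
We first bound $\ad^jP$ for $j\ge1$. By approximation let $f$ have compact support, and choose an almost analytic extension with $|\overline\partial f(z)|\lesssim|z|^{-1}|\mathrm{Im}\,z/z|^{j+1}$. By the Helffer--Sj\"ostrand formula, $\ad^jP$ is a sum of integrals of $\overline\partial f$ against $(H-z)^{-1}A_1(H-z)^{-1}\cdots A_i(H-z)^{-1}$, $1\le i\le j$. The $A_l$ are first order differential operators independent of $m$, so $|H|^{-1/2}A_l|H|^{-1/2}$ is bounded. With $\phi_r(x)=|x|^{1/2}/(|x|+r)$ it follows that
$$|(\ad^jP\,u,v)|\lesssim\int_0^\infty\|\phi_r(H)u\|\,\|\phi_r(H)v\|\,dr\le\|u\|\|v\|.$$
Since $D_s$ commutes with $\chi_\pm$, this suffices in cases (U) and (T). In case (G) we have $\ad\Pi=\Pi\,\ad\Pi+(\ad\Pi)\Pi$ and $\|\Pi G_E^{1/2}\|\le1$. Hence $\|G_E^{1/2}(\ad^j\Pi)G_E^{1/2}\|\lesssim\beta^{-j/2}$ for $j\ge1$, and $\|\ad^jG_E\|\lesssim\beta^{-1-j/2}$ by the Leibniz rule. The same argument applies to $\partial_M$, because $\|\partial_M^jP\|\lesssim M^{-j}$.
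\end{proof}

For $0<q\le1$ let $[A]_q$ be the sum of the $q$-th powers of the singular values of $A$. It is subadditive, and the trace norm satisfies
\begin{equation}\label{eq:interp}
 \|A\|_1\le\|A\|^{1-q}[A]_q.
\end{equation}

\begin{lemma}\label{lem:schatten}
With $C$ independent of $q$, and for $\delta\ge2\eps$,
\begin{align*}
 [X_\eps]_q&\lesssim\beta^{-Cq}\eps^{-1},& [X_\eps Q_\Lambda]_q&\lesssim\beta^{-Cq}\eps^{-\eta}(\Lambda+\beta^{-1/2}),\\
 [X_\eps1_{|t|>\delta}]_q&\lesssim\beta^{-Cq}\delta^{-1},& [X_\eps(M)]_q&\lesssim\beta^{-Cq}\log\big(1+(\eps M)^{-2}\big).
\end{align*}
If $\beta\ge\eps^2$ and $\Lambda\gtrsim\eps^{-1-\eta}$, then $\|X_\eps(1-Q_\Lambda)\|_1=O(\eps^\infty)$.
\end{lemma}
\begin{proof}
Let $Q$ project onto a set of modes $k$. For large $n$ and all $\delta>0$,
\begin{equation}\label{eq:cell}
 \big[(1+\delta|H|)^{-n}1_{|t|<2\delta}Q\big]_q\lesssim\sum_k(1+\delta|k|)^{-2}.
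\end{equation}
Indeed, after the dilation $\kappa_\delta$, the $k$-th component of the adjoint maps into $H^{n/2}(-2,2)$ with norm $O((1+\delta|k|)^{-n/2})$, by \eqref{eq:ell}. On the line the same bound holds with the single term $(1+\delta M)^{-2}$.

Decompose $K_\pm$ into the pieces $K_\pm1_{\delta\le|t|<2\delta}$, $\delta=2^i\eps$, $i\ge0$, in which $f$ may be replaced by $f^\delta$. The remaining piece $K_\pm1_{|t|<\eps}$ vanishes in case (G), and in case (U) $f$ itself satisfies \eqref{eq:gdelta} with $\delta=\eps$. Summing \eqref{eq:cell} gives $[K_\pm]_q\lesssim1/\eps$ and $[K_\pm Q_\Lambda]_q\lesssim\Lambda\log(1/\eps)$. Also $\|K_\pm D_s^j\|\lesssim\eps^{-j}$. The factors $(1-\chi_\pm)g(H)1_{\pm t>\delta}$ in \eqref{eq:Xloc} are treated in the same way. This proves the first, third, and fourth estimate, and all assertions in case (T).

For $\beta<\eps^2$ the second estimate follows from the first. Otherwise recall that $X_\eps$ is a sum of terms $WK_\pm W'$. By Lemma \ref{lem:comm}, $(1-Q_{\Lambda'})W'Q_\Lambda=O(\eps^\infty)$ for $\Lambda'=\eps^{-\eta/2}(\Lambda+\beta^{-1/2})$, and $\|K_\pm W'D_s^j\|\lesssim\beta^{-C}\eps^{-j}$. The remaining assertions follow.
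\end{proof}

\subsection{High tangential frequencies}

In this range the boundary symbol dominates. The curvature enters only to second order, because of \eqref{eq:sym}.

\begin{lemma}\label{lem:second}
Let $\beta\ge\eps^2$ and $1\le N\le\eps^{-1-\eta}$. If $Q$ is a spectral projection of $D_s$ on whose range $N\le|D_s|+\spk m\le2N$, then
$$\|(X^1_\eps+X_\eps^{-1}-2X_\eps^0)Q\|\lesssim\beta^{-5/2}N^{-2}\eps^{-8\eta}.$$
\end{lemma}
\begin{proof}
Put $\rho=N^{-1}\eps^{-2\eta}\ge\eps$ and $\omega=\rho^2N$, so that the claimed bound is $\beta^{-5/2}\omega^2$. As $\|X^\nu_\eps\|\le1/\beta$, we may assume $\omega\le\beta^{1/2}$, and then $N\ge\eps^{-4\eta}$. We neglect errors $O(\eps^\infty)$. Call a vector \emph{concentrated} if, up to such an error, it is supported in $|t|\lesssim\rho$ and has frequencies $|k|+\spk m\asymp N$.

\textbf{Step 1:} By \eqref{eq:ell} and \eqref{eq:gdelta}, $g^\rho(H^\nu)$ is negligible on vectors with such frequencies. Hence $X^\nu_\eps Q1_{|t|>2\rho}$ is negligible by \eqref{eq:Xloc}, and it suffices to consider concentrated vectors. Words in $H^0$ commute with $D_s$ and preserve concentration; for $G_E$ this follows from the adjoint of \eqref{eq:loc}. Multiplication by a smooth function of $s$ preserves concentration, too.

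\textbf{Step 2:} Let $u$ be concentrated; after truncation both conditions hold exactly. We have $H^\nu-H^0=\nu\tau A+\tau^2A^\nu$, with first order differential operators $A$, $A^\nu$ in the variable $s$. Apply Duhamel's formula twice in \eqref{eq:duh}, with $g=f$ and $\delta=\rho$. Each factor $\tau$ and each time integration contributes $O(\rho)$, and each factor $A$, $A^\nu$ contributes $O(N)$. Thus
\begin{equation}\label{eq:Pexp}
 P^\nu u=P^0u+\nu P'u+O(\omega^2\|u\|),\qquad\|P'u\|\lesssim\omega\|u\|,
\end{equation}
where $P'u$ is concentrated and independent of $\nu$.

\textbf{Step 3:} Let $\|u\|=1$, $v=G_E^0u$, and $v'=-G_E^0P'v$. Applying $\chi_E(P^\nu+\beta)$ to $v+\nu v'$ and using \eqref{eq:Pexp} we get
\begin{equation}\label{eq:Gexp}
 \|G^\nu_Eu-v-\nu v'\|\lesssim\beta^{-1}\big(\omega^2\|v\|+\omega\|v'\|\big).
\end{equation}
So $G_E^\nu$, and by composition every word, has an expansion like \eqref{eq:Pexp} with an additional factor $\beta^{-C}$. This proves the lemma if $\beta$ is bounded from below. In case (G) write
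$$\Delta:=\Pi^1-\Pi^0=\Pi^0\Delta+\Delta\Pi^0+\Delta^2.$$
Here $\|G_E^0\Pi^0\|\le\beta^{-1/2}$ and $\|\Pi^0v\|\le\beta^{-1/2}$, while $\Delta^2v$ and $\Delta v-P'v$ are $O(\omega^2/\beta)$. Hence $\|v'\|\lesssim\beta^{-3/2}\omega+\beta^{-2}\omega^2\lesssim\beta^{-3/2}\omega$, and \eqref{eq:Gexp} is $O(\beta^{-5/2}\omega^2)$. Now use the first expression in \eqref{eq:X}.
\end{proof}

\begin{proposition}\label{prop:high}
Let $Y_\eps=X_\eps^1-X_\eps^0$. If $\spk m\le1/\eps$ and $\Lambda\le1/\eps$, then
$$|\Tr Y_\eps|\lesssim(\eps\beta)^{-\eta}\beta^{-15/8}\spk m^{-1/6},\qquad|\Tr Y_\eps(1-Q_\Lambda)|\lesssim(\eps\beta)^{-\eta}\beta^{-3}\Lambda^{-1}.$$
\end{proposition}
\begin{proof}
For $\beta<\eps^2$ both bounds follow from $\|X^\nu_\eps\|_1\lesssim\beta^{-1-\eta}\eps^{-1}$. Otherwise split $|D_s|+\spk m$ into dyadic blocks $[N,2N)$, $N=2^i\spk m$. Those with $N>\eps^{-1-\eta}$ together are negligible. By \eqref{eq:sym}, \eqref{eq:interp} with small $q$, and Lemmas \ref{lem:schatten} and \ref{lem:second}, each other block, or a part of it, contributes at most a multiple of
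$$(\eps\beta)^{-\eta}(N+\beta^{-1/2})\min(\beta^{-1},\beta^{-5/2}N^{-2}).$$
Summation over $N\gtrsim\Lambda$ gives the second bound. Summation over all $N$ gives the first, since $\min(\beta^{-7/4},\beta^{-5/2}\spk m^{-1})\le\beta^{-15/8}\spk m^{-1/6}$.
\end{proof}

\subsection{Low tangential frequencies}

In this range the limit operator takes over. The superscript $\infty$ refers to $H^\infty=\sigma_2D_t$, and $\|\cdot\|_{(r)}$ is the norm of $H^r(\rz_t,L^2)$. By Hardy's inequality, for $0<r<\frac12$ we have $\|1_{|t|<\delta}u\|\lesssim\delta^r\|u\|_{(r)}$, and functions $\phi$ with $|\phi|+|t\phi'|\le1$ for $t\ne0$ are uniformly bounded multipliers of $H^{\pm r}$.

\begin{lemma}\label{lem:model}
For every word, $W^\infty$ has norm $O(\beta^{-C})$ with respect to $\|\cdot\|_{(\pm1/4)}$, and
\begin{equation}\label{eq:model}
 \|(W^\nu-W^\infty)Q_\Lambda u\|\lesssim\Lambda\spk m\beta^{-C}\|u\|_{(-1/4)}.
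\end{equation}
Moreover, $W^\nu$ maps the Sobolev space $H^1$ of the cylinder to $H^{1/16}$ with norm $O(\spk m\beta^{-C})$.
\end{lemma}
\begin{proof}
On the eigenspaces of $\sigma_2$ we have $P^\infty=f(\pm D_t)$. If $E$ is a half-line, write this symbol plus $\beta$ as $|\phi|^2$, with $\phi$ outer in the appropriate half-plane. The Wiener--Hopf formula $G_E^\infty=\phi(D_t)^{-1}\chi_E\overline\phi(D_t)^{-1}$ gives the first claim. If $E=\{|t|>\eps\}$, then $P^\infty$ is a Riesz projection and the roles of the two variables are exchanged. We write $\chi_E+\beta=|\phi|^2$, where $\phi$ is a multiple of $(t-\eps\pm i0)^{i\alpha}(t+\eps\pm i0)^{-i\alpha}$ and $2\pi|\alpha|=\log(1+1/\beta)$. Then $\phi^{-1}P^\infty\overline\phi{}^{-1}$ inverts $P^\infty(\chi_E+\beta)P^\infty$ on the range of $P^\infty$, and
$$\beta G^\infty_E=\chi_E-\chi_E\phi^{-1}P^\infty\overline\phi{}^{-1}\chi_E.$$
The first claim follows again.

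By \eqref{eq:duh}, $\|(f_\delta(H^\nu)-f_\delta(H^\infty))Q_\Lambda\|\lesssim\delta\Lambda\spk m$. On functions with $|D_t|\asymp2^n$, both $f^\delta(H^\nu)$ and $f^\delta(H^\infty)$ have norm $O(2^{-n}/\delta)$. Taking $\delta=2^{-n/2}$ and summing over $n$ we get \eqref{eq:model} for $P$. It extends to words by the resolvent identity and the first claim.

By duality, $\|Q_\Lambda W^\nu u\|_{(1/4)}\lesssim\Lambda\spk m\beta^{-C}\|u\|_{H^1}$, while $\|D_sW^\nu u\|\lesssim\beta^{-C}\|u\|_{H^1}$ by Lemma \ref{lem:comm}. Interpolating on each dyadic block of $D_s$ gives the last claim.
\end{proof}

\begin{proposition}\label{prop:low}
Let $H,H'$ be two of the operators $H^\nu$, with possibly different masses of modulus at most $|m|$, and mark the objects associated with $H'$ by a prime.
\begin{itemize}
 \item[a)] For $\eps=0$ and every word $W$, $(WK_\pm-W'K'_\pm)Q_\Lambda$ is of trace class.
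 \item[b)] $\big\|\big((X_\eps-X_\eps')-(X_0-X_0')\big)Q_\Lambda\big\|_1\lesssim\eps^\gamma(\Lambda\spk m/\beta)^C$.
\end{itemize}
\end{proposition}
\begin{proof}
We suppress powers of $\Lambda\spk m/\beta$. The operator in a), multiplied from the right by $1_{\delta\le|t|<2\delta}$, has norm $O(\delta^{1/4})$ by \eqref{eq:model}, and $[\,\cdot\,]_q\lesssim\min(1,1/\delta)$ by \eqref{eq:cell}. So its trace norm is $O(\min(\delta^{1/5},1/\delta))$, which is summable over dyadic $\delta$. This proves a). By \eqref{eq:hbeta} it also proves
$$\|(X_0-X_0')Q_\Lambda1_{|t|<\delta}\|_1\lesssim\delta^{1/5},$$
and hence b) in case (T).

In the other cases let $\delta=\eps^{1/64}$. By \eqref{eq:model}, Lemma \ref{lem:schatten}, and \eqref{eq:interp}, $\|(X_\eps-X_\eps')Q_\Lambda1_{|t|<\delta}\|_1\lesssim\delta^{1/5}\eps^{-\eta}$. It remains to estimate $(X_\eps-X_0)1_{|t|>\delta}$, for which we use \eqref{eq:Xloc}. The factor $g^{\delta/2}(H)$ maps $L^2$ to $H^1$ with norm $O(1/\delta)$, and it differs from its value at $\eps=0$ by $O(\eps/\delta)$. By the resolvent identity, $W_\eps-W_0$ is a sum of terms $W_{1,\eps}ZW_{2,0}$, where $Z$ is either $\Pi(1-\Phi(\eps H))$ or the indicator function of a subset of $\{|t|\le\eps\}$. In both cases $\|Zv\|\lesssim\eps^{1/16}\|v\|_{H^{1/16}}$. So Lemma \ref{lem:model} gives
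$$\|(X_\eps-X_0)1_{|t|>\delta}\|\lesssim\eps^{1/16}/\delta.$$
By Lemma \ref{lem:schatten} and \eqref{eq:interp} with $q=1/3$, the trace norm is $O(\eps^{1/64})$.
\end{proof}

\subsection{Summation of the boundary symbol}

\begin{proposition}\label{prop:flat}
For fixed $m$, $z_\eps:=\Tr X^0_\eps-a(\beta)\ell/\eps$ satisfies
$$|z_\eps|\lesssim(\eps\beta)^{-\eta}\beta^{-3/2},\qquad\big|z_\eps+c(\beta)\log\big(2\cosh(m\ell/2)\big)\big|\lesssim\eps^\gamma\beta^{-C}.$$
\end{proposition}
\begin{proof}
On the mode $k$, $X^0_\eps$ is unitarily equivalent to $X_\eps(M_k)$, $M_k=(k^2+m^2)^{1/2}$. Apply Proposition \ref{prop:low}.b) with $\nu=0$, $\ell=\pi$, $\Lambda=1$. Together with \eqref{eq:c} it gives $y(x)-y(Mx)=c\log M+O(x^\gamma\beta^{-C})$ for $1\le M\le2$. Therefore
\begin{equation}\label{eq:y}
 y(x)=-c\log x+c'+O(x^\gamma\beta^{-C}).
\end{equation}
Now $z_\eps=\sum_kr_k$, where $r_k$ is the mean value of $y(\eps M_k)-y(\eps|k+\xi|)$ over $|\xi|<\pi/\ell$. Pairing $\xi$ with $-\xi$ and using $M_k-|k|=O(1/|k|)$, Lemmas \ref{lem:comm} and \ref{lem:schatten} yield
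$$|r_k|\lesssim(|k|/\eps\beta)^{\eta}\min(\beta^{-1},\beta^{-2}k^{-2}).$$
This proves the first estimate. For the second, use this bound for $|k|>\eps^{-\gamma'}$, with small $\gamma'>0$, and \eqref{eq:y} for the other $k$. The limit is $-c$ times the sum of the mean values of $\log(M_k/|k+\xi|)$. This sum equals $\log2$ for $m=0$ by Stirling's formula, and
\begin{equation}\label{eq:cosh}
 \sum_k\log(M_k/|k|)=\log\cosh(m\ell/2).\qedhere
\end{equation}
\end{proof}

\subsection{From the cylinder to the plane}\label{sec:plane}

Operators without superscript now refer to the plane. Let $\theta_r=1_{|t|<r}$ for $0<r<t_0$, and identify the two collars. Write $A_\eps\equiv0$ if $[A_\eps]_q\lesssim(\beta^{-C}\spk m^{-1})^q$ for all $q$, uniformly in small $\eps\ge0$, and $A_\eps\to A_0$ in trace norm. Words and their adjoints converge strongly as $\eps\to0$, so this relation is preserved under multiplication by words.

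\begin{lemma}\label{lem:transfer}
For every word and $r<r'<t_0$ we have $W\theta_r\equiv\theta_{r'}W^1\theta_r$. Moreover, $K_\pm(1-\theta_r)\equiv0$ and $X_\eps(1-\theta_r)\equiv0$, both on the plane and on the cylinder.
\end{lemma}
\begin{proof}
For fixed $\delta$ and a bounded set $U$ we have $g^\delta(H)\chi_U\equiv0$, by \eqref{eq:gdelta}, ellipticity, and $|H|\ge|m|$. The second statement now follows from \eqref{eq:Xloc}. Here we use on the plane that $\Omega$ is bounded, and on the cylinder we use \eqref{eq:cell}.

The first statement is stable under products and holds for $\chi_\pm$. For $g(H)$ it holds by finite propagation speed. Let $A=\theta_{r'}G_E^1\theta_r$. The adjoint of \eqref{eq:loc} shows that $A\equiv G^1_E\theta_r$. Hence $\chi_E(P+\beta)A\equiv\chi_E\theta_r$, and applying $G_E$ gives $A\equiv G_E\theta_r$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:trace}$]
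We have
\begin{equation}\label{eq:three}
 \Tr X_\eps-a\ell/\eps=z_\eps+\Tr Y_\eps+w_\eps,
\end{equation}
where $w_\eps=\Tr\theta_r(X_\eps-X^1_\eps)\theta_r+\Tr X_\eps(1-\theta_r)-\Tr X_\eps^1(1-\theta_r)$. By Lemma \ref{lem:transfer} and \eqref{eq:interp}, $w_\eps\to w_0$ and $|w_\eps|\lesssim\beta^{-1-Cq}\spk m^{-q}$.

Combine Propositions \ref{prop:high} and \ref{prop:low}.b) for $\Lambda\asymp\eps^{-\gamma'}$ with small $\gamma'>0$. This shows that $\upsilon=\lim_{\Lambda\to\infty}\Tr Y_0Q_\Lambda$ exists and that
$$|\Tr Y_\eps-\upsilon|\lesssim\eps^\gamma(\spk m/\beta)^C.$$
Use this estimate for $\eps\le(\beta/\spk m)^{C'}$ with large $C'$, and the first estimate of Proposition \ref{prop:high} from that value on. We obtain $|\Tr Y_\eps|+|\upsilon|\lesssim\beta^{-19/10}\spk m^{-1/7}$. In the same way Proposition \ref{prop:flat} gives $|z_\eps|\lesssim\beta^{-19/10}$ for fixed $m$. The limits of the three terms in \eqref{eq:three} involve only operators with $\eps=0$, so they do not depend on the regularization.
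\end{proof}

\section{The renormalized entropy}\label{sec:4}

\begin{definition}
The \emph{renormalized entanglement entropy} of $\Omega$ is
$$S_m(\Omega)=\int_0^\infty\beta\,e_m(\Omega,\beta)\,d\beta.$$
\end{definition}

Let $\dz_R$ denote the disc of radius $R$. The constants in b) and c) below are familiar in physics, cf. \cite{Huer,KPS,CHMY}.

\begin{theorem}\label{thm:entropy}
Let $\Omega\subset\rz^2$ be a bounded open set with smooth boundary.
\begin{itemize}
 \item[a)] With a constant $\mathsf a>0$ independent of $\Omega$ and $m$,
 $$I(\{t>\eps\},\{t<-\eps\})=\mathsf a\,|\partial\Omega|\,\eps^{-1}+2S_m(\Omega)+o(1),\qquad\eps\to0.$$
 \item[b)] $S_m(\Omega)=-\frac1{12}|m|\,|\partial\Omega|+O(|m|^{-\gamma})$ as $|m|\to\infty$.
 \item[c)] $S_0(\dz_R)=-F$ with $F$ from \eqref{eq:F}.
\end{itemize}
\end{theorem}
\begin{proof}
In case (G) we have $0<a(\beta)\lesssim\min(\beta^{-1-\eta},\beta^{-3})$ by Lemma \ref{lem:schatten}. So a), with $\mathsf a=2\int\beta a(\beta)\,d\beta$, follows from Lemma \ref{lem:J}, Theorem \ref{thm:trace}, and dominated convergence. Part b) follows from \eqref{eq:largemass} and \eqref{eq:cint}.

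For c) we use (T). For $m=0$ and the half-plane, the trace density of $X_0$ is obtained by putting $M=|\xi|$ in Lemma \ref{lem:density} and integrating against $d\xi/2\pi$. By \cite[6.576.4]{GrRy}, $\int_0^\infty x|\mathsf K_{1/2+i\lambda}(x)|^2dx=\pi^2\lambda/(4\sinh\pi\lambda)$. The density is therefore
$$\frac{n(\beta)}{t^2},\qquad n(\beta)=\frac1{2\pi}\int_\rz h_\beta(p(\lambda))\,\lambda\coth(\pi\lambda)\,d\lambda.$$
The kernel of $2\Pi-1$ is off-diagonal, with entries proportional to $(\overline z-\overline z')|z-z'|^{-3}$ and its conjugate. So for every M\"obius map $w(z)$, $\Pi$ commutes with the unitary operator
$$\psi\mapsto\big(w'^{3/4}\,\overline{w'}^{1/4}\,\psi_1\circ w,\;w'^{1/4}\,\overline{w'}^{3/4}\,\psi_2\circ w\big).$$
Hence, for $\Omega=\dz_R$, $\Tr X_\eps$ is $n(\beta)$ times the sum of the hyperbolic areas of $\{|x|<R-\eps\}$ in $\dz_R$ and of $\{|x|>R+\eps\}$ in its exterior. This sum is $4\pi R/\eps-4\pi+O(\eps)$. Thus $e_0(\dz_R,\beta)=-4\pi n(\beta)$ and
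$$-S_0(\dz_R)=\frac1{2\pi^2}\int_0^\infty x\coth\frac x2\,\Big(\log(1+e^{-x})+\frac x{1+e^x}\Big)dx.$$
The two parts of the integral equal $\frac{\pi^2}2\log2-\frac54\zeta(3)$ and $2\zeta(3)$.
\end{proof}

\section{The \texorpdfstring{$F$}{F}-theorem}\label{sec:5}

By scaling, $S_m(\dz_R)$ depends only on $x=mR$; we denote it by $S(x)$. It will turn out to be even, so we consider $x>0$.

\begin{theorem}\label{thm:F}
$S$ is continuously differentiable and strictly concave on $(0,\infty)$. The function $\calF(x)=xS'(x)-S(x)$ is strictly decreasing, and
$$\lim_{x\to0}\calF(x)=F,\qquad\lim_{x\to\infty}\calF(x)=0.$$
\end{theorem}

We prove this in three steps.

\subsection{The vacuum on the light cone}

Let $\mathbf e=(\cos\varphi,\sin\varphi)$ and $\varsigma(\varphi)=2^{-1/2}(e^{-i\varphi/2},-e^{i\varphi/2})^t$, so that $(\sigma\cdot\mathbf e)\varsigma=-\varsigma$. For a positive continuous function $\varrho$ on the circle let $\calK_\varrho$ be the space of functions on $\{0<r<\varrho(\varphi)\}$ which are antiperiodic in $\varphi$ and square integrable with respect to $dr\,d\varphi$. Define $U_m:L^2(\rz^2,\cz^2)\to\calK_R$ by
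$$(U_m\psi)(r,\varphi)=\sqrt{2r}\,\varsigma(\varphi)^*\big(e^{-i(r-R)H}\psi\big)(r\mathbf e).$$
Integrating the continuity equation over the cone $\{|x|<R+x_0,\ x_0<0\}$ gives $U_m^*U_m=\chi_{\dz_R}$. Let $\calP$ be the compression of $1_{D_r<0}$ to $\calK_\varrho$, and let $V$ be the operator with the bounded kernel
\begin{equation}\label{eq:V}
 V(r,\varphi;r',\varphi')=\frac{im}{4\pi}\,\mathrm{sgn}(v)\,e^{-|mv|},\qquad v=2\sqrt{rr'}\sin\frac{\varphi-\varphi'}2 .
\end{equation}

\begin{proposition}\label{prop:cone}
$U_m:L^2(\dz_R,\cz^2)\to\calK_R$ is unitary, $U_m\Pi U_m^*=\calP+V$, and $U_0^*U_m-1$ is compact in $L^2(\dz_R,\cz^2)$.
\end{proposition}
\begin{proof}
For $\mathrm{Re}\,z>0$, $e^{-zH}\Pi$ is the convolution with
$$(H-\partial_z)\frac{e^{-|m|w}}{4\pi w}=(z+i\sigma\cdot x)\frac{(1+|m|w)e^{-|m|w}}{4\pi w^3}+m\sigma_3\frac{e^{-|m|w}}{4\pi w},\qquad w^2=z^2+|x|^2.$$
Put $z=\delta+i(r-r')$, $x=r\mathbf e-r'\mathbf e'$, and $\theta=\varphi-\varphi'$. Then $w^2=\delta^2+2i\delta(r-r')+v^2$, $\varsigma^*(z+i\sigma\cdot x)\varsigma'=\delta\cos\frac\theta2$, and $\varsigma^*\sigma_3\varsigma'=i\sin\frac\theta2$. So $U_me^{-\delta H}\Pi U_m^*$ has the kernel
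$$\frac{\delta\,\partial_\theta v}{2\pi}\,\frac{(1+|m|w)e^{-|m|w}}{w^3}+\frac{im}{4\pi}\,\frac vw\,e^{-|m|w}.$$
Since $|w|^2\ge\delta^2+v^2$, the second term converges boundedly to $V$ as $\delta\to0$. Integrate the first against $e^{-ij\theta}$, $j\in\gz+\frac12$, over $|\theta|<\pi$. Using $\cos(j\theta)(1+|m|w)e^{-|m|w}=1+O(|w|^2)$ we get
$$\frac1{2\pi i\,(r-r'-i\delta/2)}+O(\delta\log(1/\delta)),$$
locally uniformly in $r,r'>0$. This converges to the kernel of $\calP$.

$U_m$ transforms charge conjugation into complex conjugation, up to a sign. Hence $U_m(1-\Pi)U_m^*=1-\calP-V$, and $U_mU_m^*=1$.

Let $H_0$ be the massless operator, $\psi(x_0)=e^{-ix_0H}\psi$, and $\psi'(x_0)=e^{-ix_0H_0}\psi'$. By the continuity equation for $\psi'^*\psi$, the sesquilinear form of $U_0^*U_m-1$ is a multiple of the integral of $\psi'^*\sigma_3\psi$ over the solid cone. We have $|\psi'^*\sigma_3\psi|\le|\varsigma^*\psi'||\psi|+|\psi'||\varsigma^*\psi|$. A layer of thickness $\delta$ along the mantle is foliated by cones, on each of which the $L^2$-norms of $\varsigma^*\psi$ and $\varsigma^*\psi'$ are bounded. This layer, like a layer at $x_0=0$, thus contributes $O(\delta^{1/2})$ in norm. It remains to see that
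$$A=\int e^{ix_0H_0}\phi\,\sigma_3e^{-ix_0H}dx_0,\qquad\phi\in C_0^\infty(\rz^3),$$
is compact. As $\sigma_3$ anticommutes with $H_0$, an integration by parts shows that $A(H+i)$ has the same form, with a compactly supported bounded matrix function $\widetilde\phi$ in place of $\phi\sigma_3$. Finally, $\widetilde\phi(x_0,\cdot)(H+i)^{-1}$ is compact.
\end{proof}

\subsection{A determinant formula}

With the regularized determinant $\det_2$, cf. \cite{Simo}, define
$$d_\beta[\varrho]=-\log{\det}_2\big(1+(\calP+\beta)^{-1}V\big)\qquad\text{in }\calK_\varrho.$$
This is finite and nonnegative, since $\calP+V\ge0$ and $V$ is a Hilbert--Schmidt operator. It is continuous under uniform convergence of $\varrho$.

\begin{proposition}\label{prop:det}
$S_m(\dz_R)=-F-2\int_0^\infty d_\beta[R]\,d\beta$.
\end{proposition}
\begin{proof}
All operators commute with rotations. Let $\Tr_j$ be the trace over the subspace of angular momentum $j\in\gz+\frac12$, which is the mode $k=j/R$, and let $\Delta A$ denote the difference between the operators $A$ for mass $m$ and mass $0$. Take the difference of the limits in \eqref{eq:three}. By \eqref{eq:c} and \eqref{eq:cosh}, the contributions of the cylinders cancel mode by mode, so that
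\begin{equation}\label{eq:modes}
 e_m(\dz_R,\beta)-e_0(\dz_R,\beta)=\lim_{n\to\infty}\sum_{|j|<n}\big(\Tr_j\Delta h_\beta(T_+)+\Tr_j\Delta h_\beta(T_-)\big).
\end{equation}
By Proposition \ref{prop:low}.a) and Lemma \ref{lem:transfer}, $\Delta(WK_\pm)$ is of trace class in each mode. Apply this to $A=G_{E_-}K_-$ and $B=K_+$. Since $T_-K_-=K_-(1-T_+)$, we have $AB=\beta(1+\beta)h_\beta(T_-)$ and $BA=\beta(1+\beta)h_\beta(1-T_+)$. Hence
$$\Tr_j\Delta h_\beta(T_-)=\Tr_j\Delta h_\beta(1-T_+).$$

In the mode $j$, $V$ has the real kernel
$$V_j(r,r')=\frac m{2\pi}\int_0^\pi\sin(j\theta)\,e^{-2|m|\sqrt{rr'}\sin(\theta/2)}\,d\theta=-V_{-j}(r,r').$$
Expanding the exponential shows that $V_j$ is of trace class. Let $A_m=h_\beta(T_+)$ and $U=U_0^*U_m$. In the mode $j$, both $A_m-A_0$ and
$$UA_mU^*-A_0=U_0^*\big(h_\beta(\calP+V_j)-h_\beta(\calP)\big)U_0$$
are of trace class. Their traces coincide, because $U$ has an orthonormal basis of eigenvectors by Proposition \ref{prop:cone}, and in this basis the diagonal of $UA_mU^*-A_m$ vanishes. The same argument applies to $1-T_+$, and complex conjugation takes $1-\calP-V_j$ to $\calP-V_j$. By \eqref{eq:hbeta}, the right-hand side of \eqref{eq:modes} therefore equals
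$$-2\sum_{j>0}\Tr\big((\calP+V_j+\beta)^{-1}+(\calP-V_j+\beta)^{-1}-2(\calP+\beta)^{-1}\big)=2\,\partial_\beta d_\beta[R].$$
Each trace in this sum is nonnegative and $O(\beta^{-3}\|V_j\|_2^2)$. Multiply by $\beta$, integrate by Tonelli's theorem, and use Theorem \ref{thm:entropy}.c).
\end{proof}

\subsection{Convexity}

\begin{lemma}\label{lem:super}
The functional $d_\beta$ has the following properties.
\begin{itemize}
 \item[a)] $d_\beta[\varrho]+d_\beta[\varrho']\le d_\beta[\max(\varrho,\varrho')]+d_\beta[\min(\varrho,\varrho')]$.
 \item[b)] $d_\beta[\varrho]=d_\beta[R]$ if $\varrho(\varphi)=R/(\cosh\alpha+\sinh\alpha\cos(\varphi-\varphi_0))$.
\end{itemize}
\end{lemma}
\begin{proof}
a) Split $\calK_{\max(\varrho,\varrho')}$ into four summands, according to whether $\varrho(\varphi)>\varrho'(\varphi)$ or not, and whether $r<\min(\varrho,\varrho')$ or not. By the continuity of $\det_2$ we may replace the summands by finite-dimensional subspaces. On a sum $L$ of these, the functional reads
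$$\log\det(\calP+\beta)_L+\Tr\big(((\calP+\beta)_L)^{-1}V_L\big)-\log\det(\calP+V+\beta)_L.$$
As $\calP$ does not couple different angles, the first two terms are additive over the two sets of angles and cancel in the asserted inequality. For the third term it is the Hadamard--Fischer inequality.

b) We have $\varrho=R\phi'$, where $\phi$ is the lift of a M\"obius transformation of the circle. Thus
$$\sin\tfrac12(\phi(\varphi)-\phi(\varphi'))=\sqrt{\phi'(\varphi)\phi'(\varphi')}\,\sin\tfrac12(\varphi-\varphi').$$
The unitary map $u\mapsto u(r/\phi'(\varphi),\phi(\varphi))$ from $\calK_R$ to $\calK_\varrho$ therefore preserves the kernel \eqref{eq:V}. It also preserves $\calP$, since it acts on each ray by a dilation.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:F}$]
Let $m=1$ and $d(R)=d_\beta[R]$. After rescaling to $\calK_1$, the kernel \eqref{eq:V} is $R$ times an entire function of $R$. Hence $d$ is real-analytic and positive on $(0,\infty)$, and $d(R)=O(R^2)$ as $R\to0$.

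We now average as in \cite{CaHu12}. Let $\varrho_1,\dots,\varrho_n$ be the functions of Lemma \ref{lem:super}.b) with fixed $\alpha$ and $\varphi_0=2\pi i/n$, and let $\varrho_{(1)}\le\dots\le\varrho_{(n)}$ be their pointwise rearrangement. Sorting by pairwise exchanges, Lemma \ref{lem:super} gives
$$n\,d(R)\le\sum_id_\beta[\varrho_{(i)}].$$
The $\varrho_{(i)}$ are uniformly Lipschitz and have period $2\pi/n$, so they differ by $O(1/n)$ from the constants $\varrho_{(i)}(0)$. These constants are a permutation of the numbers $\varrho_i(0)$. As $d_\beta$ is uniformly continuous on compact sets of functions, letting $n\to\infty$ yields
$$d(R)\le\frac1{2\pi}\int_0^{2\pi}d\Big(\frac R{\cosh\alpha+\sinh\alpha\cos\varphi}\Big)d\varphi=d(R)+\frac{\alpha^2R^2}4d''(R)+o(\alpha^2).$$
Thus $d''\ge0$. Being analytic and not affine, $d$ is strictly convex, and it increases from $0$.

By Proposition \ref{prop:det} and monotone convergence, $S$ is strictly concave and differentiable, hence continuously differentiable, and $S(x)\to-F$ as $x\to0$. Strict concavity implies that $\calF$ is strictly decreasing. From $S(2x)-S(x)\le xS'(x)\le0$ we get $\calF(x)\to F$ as $x\to0$. By Theorem \ref{thm:entropy}.b), the concave function $u(x)=S(x)+\pi x/6$ tends to $0$ at infinity. Hence $0\le xu'(x)\le2(u(x)-u(x/2))\to0$, and $\calF=xu'-u\to0$.
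\end{proof}

\section{The extremality of discs}\label{sec:6}

\begin{theorem}\label{thm:disc}
Let $\Omega\subset\rz^2$ be a bounded open set whose boundary consists of $N\ge1$ disjoint smooth Jordan curves. Then $S_0(\Omega)\le-NF$, and equality holds if and only if $\Omega$ is a disc.
\end{theorem}

For the proof let $m=0$, fix $\beta>0$, and use the regularization (U). For a measurable set $E$ which is bounded or has bounded complement put $\calJ(E)=\calJ_\eps(E)=J(E,E^c;\beta)\ge0$. By Lemma \ref{lem:J}.b) and Theorem \ref{thm:trace}, for smooth $\Omega$,
\begin{equation}\label{eq:Jexp}
 \calJ_\eps(\Omega)=a^*|\partial\Omega|\eps^{-1}+e^*(\Omega)+o(1),\qquad e^*(\Omega)=\int_\beta^\infty e_0(\Omega,\beta')\,d\beta',
\end{equation}
with $a^*$ independent of $\Omega$. Moreover, $S_0(\Omega)=\int_0^\infty e^*(\Omega)\,d\beta$.

\subsection{Enlarging a set}

\begin{lemma}\label{lem:ssa}
If $E,E_1,E_2$ are disjoint sets of this kind, then
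$$\calJ(E\cup E_1)+\calJ(E\cup E_2)-\calJ(E\cup E_1\cup E_2)-\calJ(E)\ge\frac{\|\chi_{E_1}(P-PG_EP)\chi_{E_2}\|^2}{(1+\beta)^2}.$$
If $E_1,E_2$ are open and nonempty and $\beta$ is large, the right-hand side has a positive lower limit as $\eps\to0$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:J}.a) we may pass to finite-dimensional compressions. The left-hand side is then the sum of two Hadamard--Fischer differences for $P+\beta$, one for the four sets and one for their complements. The second is nonnegative. The first equals $-\log\det(1-BB^*)\ge\|B\|^2$, where $B=C_{11}^{-1/2}C_{12}C_{22}^{-1/2}$ and $C_{ij}=\chi_{E_i}(P+\beta-PG_EP)\chi_{E_j}$. Since $C_{ii}\le1+\beta$, the inequality follows. As $\eps\to0$, $C_{12}$ converges strongly to $\chi_{E_1}\Pi\chi_{E_2}+O(1/\beta)$, and the kernel of $\Pi$ vanishes nowhere off the diagonal.
\end{proof}

Write $\calJ(r)=\calJ(\dz_r)$.

\begin{lemma}\label{lem:pencil}
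The function $\calJ(r)$ is continuously differentiable, and on bounded sets $\calJ$ is continuous with respect to the area of the symmetric difference. Let $B_u$, $0\le u\le1$, be a smooth family of discs of radii $r(u)$, whose boundaries pass through two fixed points. Suppose that the part of $B_u$ on one side of the common chord increases, and let $L(u)$ be the length of the arc on that side. Then, for every bounded $E\supset B_0$,
$$\calJ(E\cup B_1)-\calJ(E)\le\frac1{2\pi}\int_0^1\calJ'(r(u))\,dL(u).$$
\end{lemma}
\begin{proof}
Let $A_1=P/\beta$ and $A_2=\beta G-1$; both are Fourier multipliers with compact support. By Schur's formula,
$$\calJ(E)=\log\det(1+\chi_EA_1\chi_E)+\log\det(1+\chi_EA_2\chi_E)$$
for bounded $E$. Let $A_i^E=A_i-A_i\chi_E(1+\chi_EA_i\chi_E)^{-1}\chi_EA_i$. The kernels of these operators are bounded and Lipschitz, uniformly in $E$. Set $\mathsf p_E(x)=\operatorname{tr}(A_1^E+A_2^E)(x,x)$. By Schur's formula again, for $E\subset E'$,
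\begin{equation}\label{eq:var}
 \calJ(E')-\calJ(E)=\int_{E'\setminus E}\mathsf p_E(x)\,dx+O(|E'\setminus E|^2).
\end{equation}
By the variational characterization of the inverse of a positive operator, $A_i^E$ and $\mathsf p_E$ decrease when $E$ increases.

On the boundary of a disc $B$ of radius $r$, $\mathsf p_B$ is a constant $\mathsf p(r)$, by Euclidean invariance. It is continuous in $r$, and $\calJ'(r)=2\pi r\,\mathsf p(r)$ by \eqref{eq:var}. Comparison of internally tangent discs shows that $\mathsf p$ is nonincreasing. As $\calJ\ge0$, it follows that $\mathsf p\ge0$.

The sets $E\cup B_u$ increase. Their increment between $u$ and $u+\delta$ is contained in $B_{u+\delta}\setminus B_u$. This set has area $r(u)L'(u)\delta+O(\delta^2)$, and on it $\mathsf p_{E\cup B_u}\le\mathsf p_{B_u}\le\mathsf p(r(u))+O(\delta)$. Now integrate \eqref{eq:var}.
\end{proof}

\subsection{Building a region from discs}

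\begin{proposition}\label{prop:build}
Let $A$ be the interior of a Jordan curve of class $C^{1,1}$. There exist $r_0>0$ and a positive measure $\mathfrak n$ with compact support in $(0,\infty)$, both independent of $\eps$, such that
$$\calJ(A)\le\calJ(r_0)+\int\calJ'(r)\,d\mathfrak n(r),\qquad 2\pi\Big(r_0+\int d\mathfrak n\Big)=|\partial A|.$$
\end{proposition}
\begin{proof}
The squared distance to a nearby point is strictly convex along $\partial A$. So there is an $r_*>0$ with the following property: if a circle of radius at most $r_*$ passes through two points of $\partial A$, then the short arc of $\partial A$ between them lies inside the circle and the rest of $\partial A$ lies outside.

Choose $n$ equally spaced points on $\partial A$, with $n$ large, and a Delaunay triangulation of them, cf. \cite[Chapter 9]{BCKO}. That is, no open circumscribed disc of a triangle contains one of the points. If two consecutive points form the diameter of a closed disc, this disc contains no further point. Hence the sides of the inscribed polygon are edges of the triangulation, and the angles opposite to them are acute. We keep the triangles inside the polygon; their adjacency graph is a tree.

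Start from any triangle and its circumscribed disc, of radius $r_0$. Its boundary consists of three arcs, one over each edge. Then pass through the tree. Whenever an edge is crossed, deform the disc of the old triangle into that of the new one through discs having this edge as a chord. By the Delaunay property the arc over the edge moves outward, and at the end the new vertex divides it into two arcs. Applying Lemma \ref{lem:pencil} at each step we obtain
$$\calJ(A_n)\le\calJ(r_0)+\int\calJ'\,d\mathfrak n_n,\qquad 2\pi\Big(r_0+\int d\mathfrak n_n\Big)=L_n.$$
Here $A_n$ is the union of the circumscribed discs, and $L_n$ is the total length of the final arcs, which lie over the sides of the polygon.

Each disc used is contained in the union of two circumscribed discs, so it contains none of the points. Its boundary passes through two non-consecutive points, so its radius exceeds $r_*$. The final arcs are less than half-circles, because the opposite angles are acute. Hence $L_n\to|\partial A|$.

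The segment of a circumscribed disc beyond an inner edge is contained in the adjacent triangle together with the segments over its two other edges. By induction, $A_n$ is the union of the polygon and the segments under the final arcs. So the $A_n$ are uniformly bounded and converge to $A$ in area. It remains to pass to a subsequence along which $r_0$ converges and $\mathfrak n_n$ converges weakly.
\end{proof}

\subsection{Proof of Theorem \ref{thm:disc}}

By scaling, $e^*(\dz_r)=e^*(\dz)$ does not depend on $r$. Put $\mu=1/\eps$ and $u(r)=\calJ_1(r)-2\pi a^*r$. Then $\calJ_\eps(r)=\calJ_1(\mu r)$, and $u(r)\to e^*(\dz)$ as $r\to\infty$ by \eqref{eq:Jexp}. Proposition \ref{prop:build} becomes
$$\calJ_\eps(A)-a^*\mu|\partial A|\le u(\mu r_0)+\int\mu u'(\mu r)\,d\mathfrak n(r).$$
Since $\int_{\mu_0}^{2\mu_0}u'(\mu r)\,d\mu=(u(2\mu_0r)-u(\mu_0r))/r\to0$, we get
\begin{equation}\label{eq:mean}
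 \limsup_{\mu_0\to\infty}\frac1{\log2}\int_{\mu_0}^{2\mu_0}\big(\calJ_{1/\mu}(A)-a^*\mu|\partial A|\big)\frac{d\mu}\mu\le e^*(\dz).
\end{equation}

Let $N=1$ and suppose that $\Omega$ is not a disc. We claim that some disc $B\subset\Omega$ touches $\partial\Omega$ in a disconnected set. Otherwise, for every $x\in\overline\Omega$, the nearest boundary points would form a point or a proper arc, depending upper semicontinuously on $x$. The lifts of these arcs to the universal cover $\rz\to\partial\Omega$ would define a covering of $\overline\Omega$ which is nontrivial over $\partial\Omega$. This is impossible, as $\overline\Omega$ is simply connected.

Let $E_1$ be the region between one component of $\partial\Omega\setminus\partial B$ and the corresponding arc of $\partial B$, and let $E_2=\Omega\setminus(\overline B\cup E_1)$. Both are open and nonempty. Up to null sets, $A_i=B\cup E_i$ is bounded by a Jordan curve of class $C^{1,1}$, and $|\partial A_1|+|\partial A_2|=|\partial\Omega|+|\partial B|$. Apply Lemma \ref{lem:ssa} with $E=B$ and average over $\mu$. By \eqref{eq:Jexp} for $\Omega$ and $B$, and by \eqref{eq:mean} for $A_1$ and $A_2$,
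$$e^*(\Omega)+e^*(\dz)\le2e^*(\dz),$$
with strict inequality for large $\beta$.

Let $N\ge2$, and let $E_1$ be the interior of an innermost boundary curve. Then either $\Omega$ or its exterior is the disjoint union of $E_1$ and an open set $E_2$ with $N-1$ boundary curves. Since $\calJ$ is invariant under taking complements, Lemma \ref{lem:ssa} with $E=\emptyset$ and induction give $e^*(\Omega)\le Ne^*(\dz)$, again with strict inequality for large $\beta$. Integration over $\beta$ and Theorem \ref{thm:entropy}.c) complete the proof.\qed

\end{document}
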